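\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem*{conventions}{Conventions}

\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
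\newcommand{\HH}{\mathcal H}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\git}{/\!\!/}
\newcommand{\mf}{\mathfrak}

\title[The three-torus and Langlands duality]{Donaldson--Thomas cohomology of the three-torus and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group, and let $\HH_G$ be the Donaldson--Thomas cohomology of the stack of $G$-local systems on the three-torus. We compute $\HH_G$ in terms of commuting triples and distinguished nilpotent orbits, and we prove that $\HH_G\cong\HH_{G^\vee}$ as graded vector spaces. This settles the Langlands duality conjecture for cohomological DT invariants of the three-torus. The duality was known for $\SL_n$ and $\PGL_n$ with $n$ prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The stack $\Loc_G(M)$ of $G$-local systems on a closed oriented $3$-manifold is $(-1)$-shifted symplectic \cite{PTVV} and has a natural orientation \cite{NS}. It therefore carries a Donaldson--Thomas (DT) perverse sheaf $\varphi_G$ \cite{BBBJ}. A conjecture attributed to Safronov, which accompanies the duality for skein modules discussed in \cite{Jor}, predicts that the cohomology of $\varphi_G$ does not change when $G$ is replaced by its Langlands dual $G^\vee$; see \cite{Kau,BDIKP}. For $M=T^3$, we write
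\[
\HH_G=H^*(\Loc_G(T^3),\varphi_G).
\]
Kaubrys \cite{Kau} computed $\HH_G$ for $\GL_n$, and proved $\HH_{\SL_n}\cong\HH_{\PGL_n}$ for prime $n$. An integrality theorem for all $G$ was then proved in \cite{BDIKP}. It expresses $\HH_G$ through the BPS sheaves of Levi subgroups, and leaves the task of computing and comparing these.

\subsection{Main result}
For a Levi subgroup $L\subset G$, let $S_L$ be the identity component of its centre, and set $r_L=\dim S_L$ and $W_L=N_G(L)/L$. Consider three commuting semisimple elements of $L$ together with an $\mf{sl}_2$-triple fixed by them, such that the common centraliser in $L$ is finite modulo $S_L$. Up to conjugation and multiplication by $S_L^3$, these form a finite $W_L$-set $X_L$. Put
\[
U_L=H^*(S_L^3\times BS_L)[2r_L].
\]

\begin{theorem*}
For every connected reductive group $G$ there are isomorphisms of graded vector spaces
\begin{align}
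\HH_G&\cong\bigoplus_L\bigl(\C[X_L]\otimes U_L\bigr)^{W_L},\label{formula}\\
\HH_G&\cong\HH_{G^\vee},\label{duality}
\end{align}
where $L$ runs over the conjugacy classes of Levi subgroups.
\end{theorem*}

We obtain \eqref{duality} by comparing dimensions in each degree, and do not construct a preferred isomorphism.

Formula \eqref{formula} is proved in \S\,\ref{sec:global} by stratifying and reducing to a model on affine space, as one does in degree zero DT theory \cite{BF,BBS}. For $\GL_n$ the BPS sheaf of the model was found by Davison \cite{Dav}. For general $G$ we use the mass deformation of Vafa and Witten \cite{VW}, with which Kac and Smilga \cite{KS} argued that the bound states of matrix quantum mechanics are indexed by distinguished nilpotent orbits.

The duality \eqref{duality} is proved in \S\S\,\ref{sec:flux}--\ref{sec:rest}, in a form refined by electric and magnetic fluxes. Its physical counterpart was checked case by case by Henningson and Wyllard \cite{HW1,HW2}, and the appearance of theta function identities for classical groups is their observation. We have to control the action of $W_L$ as well. For most fluxes we do so uniformly, by counting characters of finite reductive groups in two ways.

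\subsection{Applications}
For a partition $\lambda$ of $n$, let $L_\lambda\subset\SL_n$ be the corresponding Levi subgroup. For every $n$ we find
\begin{equation}\label{typeA}
\HH_{\PGL_n}\cong\HH_{\SL_n}\cong\bigoplus_{\lambda\vdash n}\bigl(U_{L_\lambda}^{W_{L_\lambda}}\bigr)^{\oplus\gcd(\lambda)^3}.
\end{equation}
Let $U^+$ be the part of $H^*((\C^\times)^3\times B\C^\times)[2]$ fixed by inversion. Then
\begin{equation}\label{typeC}
\sum_{n\geq0}\HH_{\SO_{2n+1}}x^n=\sum_{n\geq0}\HH_{\Sp_{2n}}x^n=\prod_{d\geq1}(1+x^d)^8\cdot\Sym\Bigl(\bigoplus_{d\geq1}U^+x^d\Bigr)
\end{equation}
as series of graded vector spaces, where $\Sym$ obeys the Koszul sign rule.

\begin{conventions}
Groups are complex, except in the proof of Proposition \ref{pairs}. Sheaves have complex coefficients and functors are derived. A reductive group may be disconnected unless we say otherwise. We write $X/K$ for a quotient stack and $X\git K$ for an affine quotient. Vanishing cycle functors $\phi_f$ are normalised to preserve perversity. For a reductive Lie algebra $\mf k$, we let $\Dist(\mf k)$ be the set of homomorphisms $\mf{sl}_2\to\mf k$ whose centraliser is the centre of $\mf k$, up to inner automorphisms. Equivalently, this is the set of distinguished nilpotent orbits.
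\end{conventions}

\section{The local model}\label{sec:local}

Let $K$ be a reductive group, and let $\kappa$ be a nondegenerate $K$-invariant symmetric form on $\mf k$. The critical scheme of
\[
f_\kappa:\mf k^3\to\C,\qquad f_\kappa(x_1,x_2,x_3)=\kappa(x_1,[x_2,x_3]),
\]
is the scheme of commuting triples. With $q:\mf k^3/K\to\mf k^3\git K$ the natural map, we set
\[
\mathcal F_K=q_*\phi_{f_\kappa}\C[2\dim K].
\]
We use repeatedly that $q_*$ commutes with vanishing cycles of invariant functions; see \cite{DM} for quivers and \cite{Kin} in general.

\subsection{Integrality and supports}
We need two consequences of the cohomological integrality theorems of Bu, Davison, Ib\'a\~nez N\'u\~nez, Kinjo and P\u adurariu.

\begin{theorem}[\cite{BDIKP}]\label{integrality}
\emph{(a)} If $K$ is connected then, for suitable actions of the groups $W_L$,
\[
q_*\C[2\dim K]\cong\bigoplus_L\bigl(g_{L*}\mathrm{IC}_{\mf l^3\git L}\otimes H^*(BS_L)[-r_L]\bigr)^{W_L}.
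\]
Here $L$ runs over the classes of Levi subgroups, and $g_L:\mf l^3\git L\to\mf k^3\git K$ is the natural finite map.

\emph{(b)} Let $\mathcal X$ be an oriented $(-1)$-shifted symplectic stack whose truncation is the quotient of an affine scheme of finite type by a reductive group. Assume that the tangent space at each closed point is an orthogonal representation of the stabiliser. Then the direct image of the DT sheaf on the good moduli space is the direct sum of its shifted perverse cohomology sheaves.
\end{theorem}

Suppose $K$ is connected. Applying $\phi_{f_\kappa}$ to (a) shows that $\pH^i(\mathcal F_K)=0$ for $i<r_K$, and that the BPS sheaves $\mathcal B_L=\pH^{r_L}(\mathcal F_L)$ satisfy
\begin{equation}\label{localsum}
\mathcal F_K\cong\bigoplus_L\bigl(g_{L*}\mathcal B_L\otimes H^*(BS_L)[-r_L]\bigr)^{W_L}.
\end{equation}

\begin{lemma}\label{support}
For connected $K$, the sheaf $\mathcal B_K$ is supported on $\mf s_K^3$.
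\end{lemma}

\begin{proof}
A point of the support of $\mathcal F_K$ is represented by a commuting triple $x$ of semisimple elements, whose centraliser is a Levi subgroup $L$. Some linear combination of the $x_i$ acts invertibly on $\mf k/\mf l$. Hence $\Crit(f_\kappa|_{\mf l^3})/L\to\Crit(f_\kappa)/K$ is \'etale at $x$. This map preserves the stabiliser and the d-critical structure, so the two vanishing cycle sheaves differ by a rank one local system \cite{BBDJS}. The latter is trivial near $x$ because $L$ is connected. By Luna's fundamental lemma, $\mathcal F_K$ and $\mathcal F_L$ agree near $x$. If $x\notin\mf s_K^3$ then $r_L>r_K$, so $\pH^{r_K}(\mathcal F_L)=0$.
\end{proof}

\subsection{The BPS space}
For semisimple $\mf k$, the BPS sheaf of the adjoint group is thus a vector space $V_{\mf k}$ placed at the origin. The finite group $\pi_0\Aut(\mf k,\kappa)$ acts on it.

\begin{prop}\label{mass}
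There is an isomorphism $V_{\mf k}\cong\C[\Dist(\mf k)]$ of representations of $\pi_0\Aut(\mf k,\kappa)$.
\end{prop}

\begin{proof}
Take $K=\Aut(\mf k,\kappa)$. View a representation $\rho$ of $\pi_0K$ as a local system on $\mf k^3/K$, and set $P=\pH^0(q_*\rho[2\dim K])$. Then $\phi_{f_\kappa}P$ is the space $(V_{\mf k}\otimes\rho)^K$ at the origin.

We recall a theorem of Massey \cite[Thm.~3.2]{Mas}. Let $P$ be a perverse sheaf on a closed subvariety of a smooth variety, and let $f$ be a function on the latter. The support of $\phi_{f-f(y)}P$ is contained in $\{y\}$ near $y$ if and only if the graph of $df$ meets the characteristic cycle of $P$ at most in $d_yf$ near that point. In this case the dimension of the stalk is the local intersection multiplicity. It follows that the total dimension of isolated vanishing cycles is conserved when $f$ is perturbed.

We use the perturbation
\[
f_t=f_\kappa-\frac t2\sum_i\kappa(x_i,x_i).
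\]
Its critical scheme is defined by $[x_2,x_3]=tx_1$ and the cyclic permutations of this equation. For $t\neq0$ it is $t\cdot\Hom(\mf{so}_3,\mf k)$. By Whitehead's lemma this is a finite disjoint union of reduced closed orbits. So $f_t$ is Morse--Bott, and the images of its critical orbits tend to the origin as $t\to0$.

Let $C$ be the stabiliser of a critical point. Its normal space $N$ is the virtual representation $\mf k^3-\mf k+\mf c$, and $C$ acts on the vanishing cycle of the Hessian through $\det N$. The vanishing cycles of $P$ at the corresponding point are therefore
\[
H^{-\dim C}(BC,\rho\otimes\det N).
\]
This is zero unless $C$ is finite, that is, unless the homomorphism is distinguished. In that case $\det N=(\det\mf k)^2$ is trivial and we get $\rho^C$. Summing over the orbits gives
\[
\dim(V_{\mf k}\otimes\rho)^K=\dim\bigl(\C[\Dist(\mf k)]\otimes\rho\bigr)^K
\]
for every $\rho$.
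\end{proof}

\begin{cor}\label{localcor}
Let $H\subset K$ be a normal subgroup of finite index.
\begin{itemize}
\item[(i)] Each $\pH^i(\mathcal F_H)$ is a direct sum of intersection complexes, whose supports are images of $\mf s_L^3$ for Levi subgroups $L\subset H^0$.
\item[(ii)] Suppose that $S=S_{H^0}$ is central in $H$. Then the summands of $\bigoplus_i\pH^i(\mathcal F_H)[-i]$ supported on $\mf s^3$ add up to
\[
\C_{\mf s^3}\otimes\C[\Dist(\mf h)/H]\otimes H^*(BS)[2\dim S],
\]
with the natural action of $K/H$ on each factor.
\end{itemize}
\end{cor}

\begin{proof}
For a connected group $L$, the map $L\to L_{\rm ad}\times L/[L,L]$ is an isogeny. So $\mathcal F_L$ is the external product of $\mathcal F_{L_{\rm ad}}$ with $\C_{\mf s_L^3}\otimes H^*(BS_L)[2r_L]$, compatibly with automorphisms. In particular $\mathcal B_L=\C_{\mf s_L^3}[3r_L]\otimes V_{[\mf l,\mf l]}$. Its direct image under a finite map is an intersection complex with support the whole image.

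The complex $\mathcal F_H$ is obtained from $\mathcal F_{H^0}$ by a finite direct image followed by taking $\pi_0H$-invariants. Hence (i) follows from \eqref{localsum}. Only $L=H^0$ contributes to (ii), and Proposition \ref{mass} identifies its contribution.
\end{proof}

\section{Triples and Levi subgroups}\label{sec:global}

\subsection{Stacks and orientations}
For $(K,\kappa)$ as above, write $\Loc_K=\Loc_K(T^3)$. Its truncation is $\Hom(\Z^3,K)/K$, and we denote by $p:\Loc_K\to M_K$ the map to the affine quotient. The closed points are the commuting triples $t$ of semisimple elements. If $H_t$ is the centraliser of $t$, the tangent space at $t$ is $\mf h_t^3$, so Theorem \ref{integrality}(b) applies.

Up to shift, the tangent complex at a triple $(a_1,a_2,a_3)$ is the Koszul complex
\[
\mf k\to\mf k^3\to\mf k^3\to\mf k
\]
of the operators $\mathrm{Ad}(a_i)-1$. Cancelling the copies of $\det\mf k$ in a fixed order trivialises its determinant. We orient $\Loc_K$ by the square root $\mathcal O$ of this trivialisation, and call $\varphi_K$ the resulting DT sheaf. For connected $K$, this is the orientation given by the torsion volume form \cite{NS}.

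\subsection{Comparing character stacks}
The exponential map was used for the following comparison in \cite{Kau}. We need it for disconnected groups, so we include a proof.

\begin{prop}\label{exp}
There is a nondegenerate $K$-invariant form $\kappa'$ such that the analytic germ of $\Loc_K$ at the trivial local system is isomorphic, as an oriented d-critical stack, to the germ of $\Crit(f_{\kappa'})/K$ at the origin. In particular $p_*\varphi_K$ is isomorphic to $\mathcal F_K$ near these points.
\end{prop}

\begin{proof}
We work with holomorphic germs equivariant under a maximal compact subgroup. These extend to $K$-equivariant maps on neighbourhoods saturated for the quotient map.

The identity $\mathrm{Ad}(e^x)y-y=\frac{e^{\mathrm{ad}x}-1}{\mathrm{ad}x}[x,y]$ shows that the exponential identifies the germ of $\Hom(\Z^3,K)$ with the germ of the commuting scheme in $\mf k^3$. Let $J$ be the ideal of the latter, and let $\mf m$ be the maximal ideal. The Zariski tangent space is all of $\mf k^3$. By \cite[Prop.~2.7]{Joy}, any function $f$ representing the d-critical structure modulo $J^2$ therefore has Jacobian ideal $J$. By averaging we take $f$ invariant. Write $f=f_3+r$ with $f_3$ cubic and $r\in\mf m^4$.

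The partial derivatives of $f_3$ span the quadrics $\kappa(u,[x_i,x_j])$, for $u\in\mf k$. These are alternating in $(x_i,x_j)$, so $f_3=\omega(x_1,x_2,x_3)$ for an invariant alternating $3$-form $\omega$ which vanishes when one argument is central. Such a form is $\kappa'(\cdot,[\cdot,\cdot])$ for a unique invariant symmetric form $\kappa'$ on $[\mf k,\mf k]$. As all the quadrics occur, $\kappa'$ is nondegenerate. We extend it by $\kappa$ on the centre.

Since $J$ is generated by quadrics, the derivatives of $r$ lie in $\mf mJ$. Euler's formula, applied to each homogeneous part, gives $r\in\mf m^2J$. By Nakayama's lemma $f_3+\tau r$ has Jacobian ideal $J$ for every $\tau$. So, locally in $\tau$, there is a holomorphic family of vector fields $\xi_\tau$ with coefficients in $\mf m^2$ and $\xi_\tau(f_3+\tau r)=-r$. We average $\xi_\tau$ and integrate over $0\leq\tau\leq1$. This gives an equivariant change of coordinates taking $f$ to $f_{\kappa'}$.

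The critical chart has orientation bundle $(\det\mf k)^{-2}$, which is equivariantly trivial. The two orientations thus differ by the torsor of square roots of an invariant unit, and this torsor is trivial on the germ.
\end{proof}

Now fix a connected reductive group $G$ with a form $\kappa$. Let $H\subset G$ be the centraliser of a semisimple commuting triple, and let $K=N_G(H)$. The group $H$ contains the triple, hence contains $C_G(H)$, so $K/H$ is finite. It acts freely on the open subset
\[
T_H=\{t\in Z(H)^3\mid H_t=H\}\subset Z(H)^3.
\]
The quotient is the Luna stratum of $M_G$ with stabiliser $H$. Consider the $K$-equivariant multiplication map
\[
\mu:T_H\times\Loc_H\to\Loc_G,\qquad(t,a)\mapsto ta.
\]

\begin{lemma}\label{transport}
For each $t\in T_H$, the map $\mu(t,-)$ identifies saturated analytic neighbourhoods of $1$ and $t$. Near $T_H\times\{1\}$ there is a $K/H$-equivariant isomorphism $\mu^*\varphi_G\cong\mathrm{pr}_2^*\varphi_H$.
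\end{lemma}

\begin{proof}
The Koszul complex of $t$ on $\mf g/\mf h$ is acyclic. So $\mu(t,-)$ is \'etale at $1$, where it preserves the stabiliser, and the first claim is Luna's lemma.

The symplectic forms are obtained by transgression from $BH$ and $BG$, so $\Loc_H\to\Loc_G$ preserves them. Translation by a central triple preserves them too. Indeed, it twists the evaluation map by a $Z(H)$-local system on $T^3$, and this has no effect on the pulled back form because the space of closed $2$-forms of degree $2$ on $BH$ is discrete. Hence the d-critical structures pulled back by the smooth maps $\mu$ and $\mathrm{pr}_2$ agree on each slice $\{t\}\times\Loc_H$. Since $T_H$ is reduced, they agree.

The ratio of the two trivialisations of the determinant is, up to a constant sign, the torsion of the acyclic Koszul complex on $\mf g/\mf h$. To evaluate it at a point, filter $\mf g/\mf h$ with one-dimensional quotients. On each quotient the complex is the cone of a nonzero scalar acting on a complex of Euler characteristic zero, so its torsion is $\pm1$. The ratio is therefore a locally constant $K$-invariant sign on the reduced stack. It has an invariant square root, which identifies the orientations. We conclude by compatibility of DT sheaves with smooth pullback \cite{BBBJ}.
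\end{proof}

\subsection{The DT cohomology}
\begin{defin}\label{discrete}
Let $L$ be a connected reductive group. A \emph{datum} in $L$ consists of commuting semisimple elements $a_1,a_2,a_3\in L$ and a homomorphism $\psi:\mf{sl}_2\to\mf l$ fixed by them. It is \emph{discrete} if its centraliser in $\mf l$ is $\mf s_L$. We let $Y_L$ be the set of conjugacy classes of discrete data, so that $X_L=Y_L/S_L^3$.
\end{defin}

There are finitely many classes of $\psi$. In the centraliser of $\psi$ modulo $S_L$, a semisimple triple with finite centraliser is rigid. Thus $X_L$ is finite, and $Y_L$ is a disjoint union, indexed by $X_L$, of homogeneous spaces of $S_L^3$ with finite stabilisers. For a Levi subgroup $L\subset G$, forgetting $\psi$ gives a finite map $\pi_L:Y_L\to M_G$.

\begin{theorem}\label{sheaf}
There is an isomorphism
\[
p_*\varphi_G\cong\bigoplus_L\bigl(\pi_{L*}\C_{Y_L}\otimes H^*(BS_L)\bigr)^{W_L}[2r_L].
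\]
\end{theorem}

\begin{proof}
By Theorem \ref{integrality}(b), the left side is the sum of its shifted perverse cohomology sheaves. By Lemma \ref{transport}, Proposition \ref{exp} and Corollary \ref{localcor}(i), each of these is locally a sum of intersection complexes. The decomposition by dimension of support is unique, so it glues. Hence the left side is a sum of shifted intersection complexes. So is the right side, because $Y_L$ is smooth and $\pi_L$ is finite. It remains to compare local systems at general points of the supports.

Call a centraliser $H$ \emph{generic} if $S_{H^0}$ is central in $H$. Near a triple $t$, the supports on the left are the images of $t\exp(\mf s_L^3)$, for Levi subgroups $L\subset H_t^0$. A general point of such a set has centraliser $C_{H_t}(S_L)$, which is generic, and there the set coincides with the Luna stratum. So we only need to consider the strata $T_H/(K/H)$ with $H$ generic and $K=N_G(H)$.

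Put $S=S_{H^0}$. By Lemma \ref{transport}, the graded local system attached to such a stratum becomes constant on $T_H$. By Proposition \ref{exp} for $K$ and Corollary \ref{localcor}(ii), it is associated with the $K/H$-representation
\begin{equation}\label{monodromy}
\C[\Dist(\mf h)/H]\otimes H^*(BS)[2\dim S].
\end{equation}

On the right, let $Y_L^\circ\subset Y_L$ be the dense open set where the centraliser $H$ in $G$ of the triple is contained in $L$. There $H$ is generic, $S_{H^0}=S_L$, and $\psi$ is distinguished in $\mf h$. Conversely, a triple with generic centraliser $H$ and a distinguished $\psi$ define a point of $Y_L^\circ$ for $L=C_G(S_{H^0})$. The group $W_L$ acts freely on $Y_L^\circ$, and we get
\[
\coprod_LY_L^\circ/W_L=\coprod_H\bigl(T_H\times\Dist(\mf h)/H\bigr)\big/(N_G(H)/H),
\]
where $H$ runs over the classes of generic centralisers. So the right side also gives the local systems \eqref{monodromy}.
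\end{proof}

Translations act trivially on the cohomology of a torus, so $H^*(Y_L)=\C[X_L]\otimes H^*(S_L^3)$ as $W_L$-modules. Formula \eqref{formula} follows by taking cohomology.

\section{Fluxes and finite groups}\label{sec:flux}

\subsection{The refined statement}
Let $G$ be semisimple and simply connected, with centre $Z$, and let $G'$ be the simply connected cover of $G^\vee$. The centre of $G'$ is the character group $\widehat Z$. The classes of Levi subgroups of $G$ and $G'$ correspond, with the same groups $W_L$. The $W_L$-modules $U_L$ are isomorphic as well, since rational representations of finite groups are self-dual.

For $m\in Z^3$, we define $X_L(m)$ as in Definition \ref{discrete}, but with the relations
\[
[a_2,a_3]=m_1,\qquad[a_3,a_1]=m_2,\qquad[a_1,a_2]=m_3.
\]
The group $Z^3$ acts on $X_L(m)$ by multiplication. For $\chi\in\widehat Z^3$, let $V_L(m,\chi)$ be the $\chi$-eigenspace of $\C[X_L(m)]$. We call $(m,\chi)$ a \emph{flux}, and denote by $h_G(m,\chi)$ the Poincar\'e series of
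\[
\bigoplus_L\bigl(V_L(m,\chi)\otimes U_L\bigr)^{W_L}.
\]

\begin{theorem}\label{refined}
For every flux we have $h_G(m,\chi)=h_{G'}(\chi,m)$.
\end{theorem}

This implies \eqref{duality}. Indeed, let $G_0$ be a connected reductive group whose derived group has simply connected cover $G$. Let $Z_1=\ker(G\to G_0)$, and let $Z_2\subset\widehat Z$ be the annihilator of the preimage of $S_{G_0}$. Lifting triples modulo $S_{G_0}^3$ identifies the set $X_L$ for $G_0$ with $\coprod_{m\in Z_1^3}X_L(m)/(Z_2^\perp)^3$. By \eqref{formula}, the Poincar\'e series of $\HH_{G_0}$ is that of $U_{G_0}$ multiplied by
\[
\sum_{m\in Z_1^3,\ \chi\in Z_2^3}h_G(m,\chi).
\]
Passing to the dual root datum exchanges $Z_1$ and $Z_2$.

Both sides of Theorem \ref{refined} are multiplicative in $G$, so from now on $G$ is almost simple. Let $B\subset Z\times\widehat Z$ be the subgroup generated by the three elements $b_i=(m_i,\chi_i)$. We call $B$ \emph{isotropic} if $\chi_i(m_j)=\chi_j(m_i)$ for all $i,j$, that is, if it is isotropic for the standard alternating pairing. Then $|B|\leq|Z|$. Since $Z$ is cyclic or $(\Z/2)^2$, an isotropic $B$ is generated by two elements.

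\begin{lemma}\label{isotropic}
If $B$ is not isotropic then $h_G(m,\chi)=0$. Otherwise $h_G(m,\chi)$ depends only on $B$.
\end{lemma}

\begin{proof}
Conjugation by $a_1$ multiplies a triple by $(1,m_3,m_2^{-1})$. So this element acts trivially on $X_L(m)$, and a nonzero eigenspace has $\chi_2(m_3)=\chi_3(m_2)$. The other conditions follow in the same way. The substitution $a_1\mapsto a_1a_2$ is a $W_L$-equivariant bijection on classes of data, and replaces $b_2$ by $b_2b_1^{-1}$. Such elementary operations act transitively on the generating triples of a finite abelian group with two generators.
\end{proof}

\subsection{Two counts}
By a \emph{pair} $\mathbf G=(G_1,G_2)$ we mean two connected reductive groups with the same adjoint group, such that $G_1$ has simply connected derived group and $G_2$ has connected centre. The dual pair is $\mathbf G^\vee=(G_2^\vee,G_1^\vee)$. A Levi subgroup of the adjoint group determines a Levi pair $\mathbf L=(L_1,L_2)$.

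The group $G_2$ acts on $G_1$ by conjugation. By Steinberg's connectedness theorem, $C_{G_2}(a)$ is connected for every semisimple $a\in G_1$. A datum in $\mathbf G$ is a tuple $(a,b,c,\psi)$ as in Definition \ref{discrete}, except that $a\in G_1$ and $b,c\in C_{G_2}(a)$. It is discrete if its centraliser in the adjoint group is finite. Let $X(\mathbf G)$ be the finite set of discrete data modulo conjugation and multiplication by $S_{G_1}\times S_{G_2}^2$.

\begin{prop}\label{pairs}
For every Levi pair $\mathbf L$ of $\mathbf G$, the $W_L$-modules $\C[X(\mathbf L)]$ and $\C[X(\mathbf L^\vee)]$ are isomorphic.
\end{prop}

\begin{proof}
Choose representatives of all the sets $X(\mathbf L)$ and $X(\mathbf L^\vee)$ over a number field, and let $\ell$ be a large prime that splits completely in it. By spreading out, the split forms over $\overline{\mathbb F}_\ell$ give the same $W_L$-sets, and the Frobenius $F$ acts trivially on them. The trace of $w$ on $\C[X(\mathbf L)]$ is then $|X(\mathbf L_w)^F|$, where $\mathbf L_w$ is the $F$-stable Levi pair obtained by twisting with $w$. So it is enough to prove
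\begin{equation}\label{fixed}
|X(\mathbf M)^F|=|X(\mathbf M^\vee)^F|
\end{equation}
for every $F$-stable Levi pair $\mathbf M$, where $\mathbf M^\vee$ carries the dual Frobenius. We compute in two ways the number
\[
n(\mathbf M)=\sum_a\bigl|\Irr C_{M_2}(a)^F\bigr|,
\]
where $a$ runs over the $M_2^F$-classes of semisimple elements of $M_1^F$.

\smallskip
\emph{Step 1: Counting conjugacy classes.} The number $n(\mathbf M)$ counts rational classes of commuting $(a,b,u)$, with $b\in M_2$ semisimple and $u\in M_2$ unipotent. As $\ell$ is large, the Jacobson--Morozov theorem lets us replace $u$ by $\psi$ without changing the geometric classes or their component groups. Let $C\subset M_2$ be the centraliser of $(a,b,\psi)$, which is reductive.

By Lang's theorem, an $F$-stable geometric class contains as many rational classes as there are $F$-conjugacy classes in $\pi_0C$. This is also the number of $F$-stable conjugacy classes in $\pi_0C$. Hence $n(\mathbf M)=|\Omega^F|$, where $\Omega$ is the set of geometric classes of $(a,b,\psi,\gamma)$ with $\gamma\in\pi_0C$.

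Choose a semisimple $c\in\gamma$ and a maximal torus $S$ of its centraliser in $C$. Then $(a,b,c,\psi)$ is a discrete datum in the Levi pair $\mathbf L$ centralising $S$, and $S=S_{L_2}$. Conversely, for any discrete datum in $\mathbf L$, the torus $S_{L_2}$ is maximal in its centraliser. Every semisimple element of $\gamma$ is $C^0$-conjugate to an element of $cS$; see \cite[\S\,1]{DiM}. Thus $\Omega$ is the disjoint union, over the classes of $\mathbf L$, of the sets of discrete data in $\mathbf L$ modulo the normaliser of $\mathbf L$ and multiplication of $c$ by $S_{L_2}$.

Before dividing by the relative Weyl group, such a set is a union, indexed by $X(\mathbf L)$, of homogeneous spaces of $S_{L_1}\times S_{L_2}$ with finite stabilisers. Lang's theorem gives
\begin{equation}\label{firstcount}
n(\mathbf M)=\sum_{\mathbf L}\frac{|S_{L_1}^F|\,|S_{L_2}^F|}{|(N_{M_2}(L_2)/L_2)^F|}\,|X(\mathbf L)^F|,
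\end{equation}
the sum being over the rational classes of $F$-stable Levi pairs of $\mathbf M$.

\smallskip
\emph{Step 2: Counting characters.} We use Lusztig's Jordan decomposition \cite[Prop.~5.1]{Lus88}. For a connected reductive $H$, the set $\Irr H^F$ is partitioned into series indexed by the rational semisimple classes $s$ of the dual group. The group $(\pi_0C(s))^F$ acts on the unipotent characters of $(C(s)^0)^F$. The size of the series is the sum, over the orbits, of the order of a stabiliser.

We apply this to $H=C_{M_2}(a)$. Let $T_1,T_2$ be corresponding $F$-stable maximal tori, let $W$ be the Weyl group of $\mathbf M$, and write $F=\ell\theta$ on cocharacters. For $(a,s)\in T_1\times T_2^\vee$, choose a base of the root system
\[
\Phi_{a,s}=\{\alpha\mid\alpha(a)=1,\ \alpha^\vee(s)=1\}.
\]
Let $A\subset W$ be the stabiliser of $a$, $s$ and this base. Let $\Xi$ be the set of $\sigma\in W\theta$ preserving the base and satisfying
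\[
\sigma(a)^\ell=a,\qquad\sigma^{-1}(s)^\ell=s.
\]
The Weyl group of $H$ is the full stabiliser of $a$ in $W$. So $A=\pi_0C_{H^\vee}(s)$, and the rational classes lying over the $W$-orbit of $(a,s)$ are the $A$-conjugacy classes in $\Xi$. Let $\mathcal U(\sigma)$ be the set of unipotent characters of the group with root system $\Phi_{a,s}^\vee$ and diagram automorphism $\sigma^{-1}$. Then
\begin{equation}\label{secondcount}
n(\mathbf M)=\sum_{(a,s)\in(T_1\times T_2^\vee)/W}\ \sum_{\sigma\in\Xi/A}\ \sum_{\rho\in\mathcal U(\sigma)/C_A(\sigma)}|\mathrm{Stab}_{C_A(\sigma)}(\rho)|.
\end{equation}

The $C_A(\sigma)$-set $\mathcal U(\sigma)$ is unchanged when the root system is dualised and $\sigma$ is inverted. Indeed, it is a product, over the $\sigma$-orbits of components, of sets of unipotent characters of simple groups. Field automorphisms act trivially on these sets. Types $B_n$ and $C_n$ have equally many unipotent characters and no graph automorphisms, and the other types are self-dual; see \cite{Lus84} and \cite[\S\,4.5]{GM}. The substitution $(a,s,\sigma)\mapsto(s,a,\sigma^{-1})$ in \eqref{secondcount} now gives $n(\mathbf M)=n(\mathbf M^\vee)$.

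\smallskip
Duality matches the terms of \eqref{firstcount} for $\mathbf M$ and $\mathbf M^\vee$, and preserves the fractions. The term $\mathbf L=\mathbf M$ has nonzero coefficient, so \eqref{fixed} follows by induction on the semisimple rank.
\end{proof}

\begin{cor}\label{cyclic}
Theorem \ref{refined} holds when $B$ is cyclic.
\end{cor}

\begin{proof}
For $z\in Z$ and $\eta\in\widehat Z$, write $h_G[z,\eta]$ for the value of $h_G$ when $B=\langle(z,\eta)\rangle$. Take subgroups $Z_1\subset Z$ and $Z_2\subset\widehat Z$. By adjoining central tori, we form a pair with
\[
[G_1,G_1]=G,\qquad Z\cap S_{G_1}=Z_2^\perp,\qquad[G_2,G_2]=G/Z_1.
\]
Lifting data to $G$ gives
\[
X(\mathbf L)=\coprod_{z\in Z_1}X_L(z,1,1)\big/(Z_2^\perp\times Z\times Z).
\]
The dual pair has the same description in terms of $G'$, with $Z_1$ and $Z_2$ exchanged. By Proposition \ref{pairs},
\begin{equation}\label{partial}
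\sum_{z\in Z_1,\,\eta\in Z_2}h_G[z,\eta]=\sum_{z\in Z_1,\,\eta\in Z_2}h_{G'}[\eta,z].
\end{equation}
Let $k$ be prime to $|Z|$. Then $h_G[z^k,\eta^k]=h_G[z,\eta]$ by Lemma \ref{isotropic}, and $h_G[z,\eta^k]=h_G[z,\eta]$ by Galois conjugation of eigenspaces. So $h_G[z,\eta]$ depends only on $\langle z\rangle$ and $\langle\eta\rangle$, and likewise for $G'$. The claim follows from \eqref{partial} by M\"obius inversion in $Z_1$ and $Z_2$.
\end{proof}

\section{The remaining fluxes}\label{sec:rest}

We are left with non-cyclic isotropic subgroups $B$. These require $|Z|\geq4$, so $G$ has type $A$ or $D$, and $G'\cong G$. In type $D_n$ with $n$ odd we have $Z\cong\Z/4$. The only such $B$ is then the $2$-torsion subgroup, which is its own dual, so there is nothing to prove.

\subsection{Special linear groups}
Let $G=\SL_n$, and identify both $Z$ and $\widehat Z$ with $\Z/n$.

\begin{lemma}\label{sln}
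Let $L$ have blocks of sizes $n_i$, and let $d=\gcd(n_i)$. Suppose that
\[
(m,\chi)=\tfrac nd(m',\chi'),\qquad m',\chi'\in(\Z/d)^3,\qquad m'\times\chi'=0,
\]
where $\times$ is the cross product. Then $V_L(m,\chi)$ is the trivial one-dimensional $W_L$-module. For all other fluxes it is zero.
\end{lemma}

\begin{proof}
After elementary operations we may assume $m=(0,0,m_3)$, with $m_3$ of order $r$. A datum is discrete when it is irreducible on each block. The $i$-th block is then the tensor product of an $r$-dimensional irreducible representation of $\langle a_1,a_2,a_3\rangle$ with the $(n_i/r)$-dimensional one of $\mf{sl}_2$. In particular $r\mid d$.

The block is determined by the arbitrary nonzero scalars $\alpha_i,\beta_i,\gamma_i$ by which $a_1^r,a_2^r,a_3$ act. The conditions $\det a_j=1$ say that
\[
\prod_i\alpha_i^{n_i/d},\qquad\prod_i\beta_i^{n_i/d},\qquad\prod_i\gamma_i^{n_i/d}
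\]
lie in given cosets of $\mu_{d/r}$, $\mu_{d/r}$ and $\mu_d$. These three monomials are primitive, so their values label the elements of $X_L(m)$. They are $W_L$-invariant, and $Z^3$ acts on them through the surjection onto $\mu_{d/r}^2\times\mu_d$. Hence $\chi$ occurs, and then just once, if and only if $\chi_1,\chi_2$ are killed by $d/r$ and $\chi_3$ is killed by $d$. This is the stated condition.
\end{proof}

The condition is symmetric in $m$ and $\chi$, which proves Theorem \ref{refined} in type $A$.

\subsection{Spin groups}
Let $G=\Spin_N$ with $4\mid N$. Write $Z=\{1,o,s,so\}$, where $o$ generates the kernel of $G\to\SO_N$. Let $v$ and $\varsigma$ be the characters with kernels $\langle o\rangle$ and $\langle s\rangle$. We call $s$, $so$, $\varsigma$ and $\varsigma v$ \emph{spinorial}. After composing with an outer automorphism, the isomorphism $G'\cong G$ matches each nontrivial character with the generator of its kernel. Duality then exchanges the two factors of $Z\times\widehat Z=Z\times Z$.

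There are fifteen isotropic subgroups of order $4$. Seven are self-dual: the three groups $\langle z\rangle\times\langle z\rangle$, and the graphs of the four automorphisms of $Z$ with square $1$. The other eight form four dual couples, two of which are exchanged by the outer involution. This leaves three identities. We represent them by the following fluxes $(m_1,m_3;\chi_1,\chi_3)$, always with $m_2$ and $\chi_2$ trivial:
\[
\begin{array}{ll}
\mathrm I=(1,1;v,\varsigma),\qquad&\mathrm I'=(o,s;1,1),\\
\mathrm{II}=(1,o;v,\varsigma),&\mathrm{II}'=(o,s;1,v),\\
\mathrm{III}=(1,s;\varsigma,v),&\mathrm{III}'=(o,s;\varsigma,1).
\end{array}
\]

\begin{lemma}\label{reduction}
It suffices to show that $V_G(m,\chi)$ has the same dimension for the two fluxes in each row, for all positive $N$ divisible by $4$.
\end{lemma}

\begin{proof}
A Levi subgroup $L$ has derived group $D=\prod_i\SL_{n_i}\times\Spin_{N_0}$, where $N=N_0+2\sum n_i$ and $N_0\neq2$. The last factor is omitted if $N_0=0$. The space $V_L(m,\chi)$ vanishes unless $m\in D^3$ and $\chi$ is trivial on $(Z\cap S_L)^3$. If these conditions hold, $\chi$ defines a character of $(Z(L)/S_L)^3$, hence of $Z(D)^3$. Then $V_L(m,\chi)$ is the tensor product of the top spaces $V$ of the factors of $D$, for the induced fluxes.

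If $N_0=0$, then $o\notin D$ and $v$ is nontrivial on $Z\cap S_L$. Each of the six fluxes involves $o$ or $v$, so $V_L=0$.

Let $N_0\geq4$. If some $n_i$ is odd, then $D$ contains no spinorial element and $o\in S_L$. Each flux has a spinorial entry, so again $V_L=0$. If all $n_i$ are even, then $Z\subset D$, $Z\cap S_L=1$ and $4\mid N_0$. On $\SL_{n_i}$, a spinorial element induces $-1$, a spinorial character induces the quadratic character of $\mu_{n_i}$, and $o,v$ induce $1$. By Lemma \ref{sln}, this factor contributes a line in the first two rows. In the third row it contributes a line if $4\mid n_i$, and zero otherwise. When all these factors are nonzero, the flux induced on $\Spin_{N_0}$ has the same name as the original one, up to an outer automorphism.

Finally, $W_L$ acts trivially on $V_L$. It is generated by permutations of equal blocks and by dualising a block, and these do not affect $\Spin_{N_0}$ because the $n_i$ are even. Permutations act trivially on a tensor power of a line. For $\SL_{n_i}$ the cube of the centre is transitive on the classes of discrete data, so dualising fixes the line as soon as it fixes one class. For the trivial induced $m$, take the trivial triple with a principal $\psi$. For $m_3=-1$, take the quaternion units in $\SL_2$ and $a_3=1$, tensored with an irreducible representation of $\mf{sl}_2$.
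\end{proof}

For a power series $u$ in $x$, write $u_k=u(x^k)$, and put $S^2u=(u^2+u_2)/2$ and $\Lambda^2u=(u^2-u_2)/2$. Set
\[
\mathsf f=\prod_{n\geq1}(1+x^{2n-1}),\qquad\mathsf g=\prod_{n\geq1}(1-x^{2n-1}),\qquad R=\prod_{n\geq1}(1+x^{2n}).
\]
Then $\mathsf f\mathsf g=\mathsf g_2=1/R$. The series $E=(\mathsf f+\mathsf g)/2$ and $O=(\mathsf f-\mathsf g)/2$ count finite sets of odd positive integers, of even and odd cardinality respectively. We also put
\[
\Psi=\bigl(EO(E+O)R\bigr)_2=\frac{\mathsf f_2^2-\mathsf g_2^2}{4\mathsf g_2}.
\]

\begin{lemma}\label{series}
For $4\mid N$, the dimension of $V_G(m,\chi)$ is the coefficient of $x^N$ in the following series:
\[
\begin{array}{rlrl}
\mathrm I:&(E^4-E_2^2)/4,\qquad&\mathrm I':&S^2\Psi,\\
\mathrm{II}:&(O^4-O_2^2)/4,&\mathrm{II}':&\Lambda^2\Psi,\\
\mathrm{III}:&\Lambda^2\bigl((ER)_2\bigr),&\mathrm{III}':&S^2\bigl((OR)_2\bigr).
\end{array}
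\]
\end{lemma}

\begin{proof}
A datum is discrete when $\C^N$ is a sum of pairwise non-isomorphic orthogonal irreducible representations, which we call \emph{parts}. Its centraliser in the orthogonal group consists of the sign changes of the parts. We use the following rule in the Clifford algebra. If $g\in\SO_N$ is an involution with $(-1)$-eigenspace $P$, and $h\in\SO_N$ commutes with $g$, then their lifts have commutator $1$ or $o$ according as $\det(h|_P)$ is $1$ or $-1$.

\smallskip
\emph{Fluxes $\mathrm I$ and $\mathrm{II}$.} A part is a sign character of $\Z^3$ tensored with an odd-dimensional representation of $\mf{sl}_2$. Suppose $a_3$ has different signs on two parts. Changing the sign of both parts multiplies the triple by an element of $\langle o\rangle^2\times\{o\}$, on which $\chi$ is $-1$. Such data do not contribute. So $a_3$ is central, and we use the third factor of $Z^3$ to make $a_3=1$.

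It remains to count functions on the $\SO_N$-classes of $(a_1,a_2,\psi)$ which are odd in $a_1$ and even in $a_2$. As the parts have odd dimension, these are also classes under the full orthogonal group. A class consists of four sets of odd integers, indexed by the sign characters of $\Z^2$. The conditions $\det a_1=\det a_2=1$ say that the four cardinalities have the same parity. By the rule above, this parity is even for $m_3=1$ and odd for $m_3=o$. Each of the three nontrivial sign changes permutes the four sets by two transpositions, and the values of $\chi$ on them add up to $-1$. This gives the first two series on the left.

\smallskip
\emph{The other four fluxes.} Now $a_1a_2=-a_2a_1$ on $\C^N$. A part is a two-dimensional representation, labelled by the three signs $a_1^2,a_2^2,a_3$, tensored with a $d$-dimensional representation of $\mf{sl}_2$. If $a_1^2=a_2^2=-1$ then $d$ is even and $(\det a_1,\det a_2)=(1,1)$ on the part. For the other three choices $d$ is odd, and $(\det a_1,\det a_2)$ takes the three nontrivial values.

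All parts have even dimension. Hence an isomorphism class with $\det a_1=\det a_2=1$ splits into two $\SO_N$-classes, exactly one of which has $m_3=s$. Let $P^\pm$ be the eigenspaces of $a_3$. By the rule, $m_2=1$ means that $\det a_1=1$ on both, while $m_1$ records the common value of $\det a_2$ on them. Changing the sign of $a_1$ or $a_2$ fixes each $\SO_N$-class, and changing the sign of $a_3$ exchanges $P^+$ and $P^-$.

For $\mathrm I'$ and $\mathrm{II}'$, the character $\chi$ is trivial on $\langle o\rangle^3$. Each of $P^\pm$ has determinants $(1,-1)$, and is therefore counted by $((OE^2+EO^2)R)_2=\Psi$. We get $S^2\Psi$ for $\chi_3=1$, and $\Lambda^2\Psi$ for $\chi_3=v$.

For $\mathrm{III}$ and $\mathrm{III}'$, we have $\chi_1(o)=-1$. Changing the sign of one part shows that a datum contributes only if $\det a_1=1$ on every part. Each of $P^\pm$ is then counted by $(ER)_2$ if $m_1=1$, and by $(OR)_2$ if $m_1=o$. The lifts of such an $\SO_N$-class span one line on which $\langle o\rangle^3$ acts by $\chi$. Conjugating by $a_2$ and $a_1$ shows that $(s,1,1)$ and $(1,s,1)$ act trivially on this line, as $\chi$ requires.

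The element $(1,1,s)$ permutes these lines by exchanging $P^+$ and $P^-$. If $P^+\cong P^-$, the exchange is conjugation by an involution whose $(-1)$-eigenspace is isomorphic to $P^+$. Its lift commutes with $a_1$, so $(1,1,s)$ acts on that line by $+1$. We get the exterior square for $\chi_3=v$ and the symmetric square for $\chi_3=1$.
\end{proof}

\subsection{End of the proof}
We show that the two series in each row of Lemma \ref{series} are equal. For the third row, this amounts to
\[
(E^2-O^2)R^2=\bigl((E+O)R\bigr)_2,
\]
and both sides equal $R$. For the first two rows we take the sum and the difference of the two equations. Using $\mathsf f\mathsf g=\mathsf g_2$, they simplify to
\begin{equation}\label{theta}
\mathsf f^4+\mathsf g^4=\frac{2\mathsf f_2^4}{\mathsf g_2^2},\qquad\mathsf f^2+\mathsf g^2=\frac{2\mathsf f_4^2}{\mathsf g_2\mathsf g_4}.
\end{equation}
Let $\vartheta(x)=\sum_{k\in\Z}x^{k^2}$ and $\mathsf p=\prod_{n\geq1}(1-x^{2n})$, so that $\mathsf p_2=\mathsf p/\mathsf g_2$. Jacobi's triple product gives $\mathsf f^2=\vartheta(x)/\mathsf p$ and $\mathsf g^2=\vartheta(-x)/\mathsf p$. Thus \eqref{theta} is the couple of classical identities
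\[
\vartheta(x)^2+\vartheta(-x)^2=2\vartheta(x^2)^2,\qquad\vartheta(x)+\vartheta(-x)=2\vartheta(x^4).
\]
By Lemma \ref{reduction}, this finishes the proof of Theorem \ref{refined}, and hence of \eqref{duality}.

\medskip
Formula \eqref{typeA} now follows from Lemma \ref{sln} with $m=0$. For \eqref{typeC}, consider $L=\prod_i\GL_{n_i}\times\Sp_{2n_0}$. Each $X_{\GL_{n_i}}$ is a point. An element of $X_{\Sp_{2n_0}}$ consists of eight sets of even positive integers, one for each sign character of $\Z^3$, with total sum $2n_0$. The group $W_L$ is a product of hyperoctahedral groups and acts trivially on $X_L$. Taking invariants in $U_L$ and summing over $L$ gives \eqref{typeC}.

\end{document}
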